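\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Optimal widths for scars]{Optimal widths for scarred quasimodes on hyperbolic manifolds}
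\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact hyperbolic $n$-manifold, Eswarathasan and Silberman realized every invariant measure, and in particular the Liouville measure of an embedded totally geodesic submanifold $M$, as a limit of quasimodes of width $(2\pi+\eps)h/|\log h|$. We give a formula for the optimal constant for every such $M$. It is smaller than $2\pi$ exactly when $\dim M>n/2$, and it equals $3\pi/2$ for hypersurfaces when $n\ge3$.

For an arbitrary measure without full support the optimal constant lies between $4\pi/3$ and $2\pi$, and both bounds are sharp. In particular, semiclassical measures of eigenfunctions have full support on every compact hyperbolic manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how accurately a function can solve the Laplace eigenvalue equation while concentrating in a prescribed way. Let $N$ be a compact connected Riemannian manifold of dimension $n\geq2$, with geodesic flow $\phi^t$ on the unit tangent bundle $SN$. We identify vectors with covectors, and throughout we write
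\[ T=|\log h|. \]
Normalized functions $u_h\in L^2(N)$ have \emph{quantum limit} $\mu$ if $\langle\Op_h(a)u_h,u_h\rangle\to\mu(a)$ for all $a\in C_c^\infty(T^*N)$.

\begin{defn}
The \emph{width constant} $\cC(\mu)$ of an invariant probability measure $\mu$ on $SN$ is the infimum of those $C$ for which $\mu$ is the quantum limit, along some sequence $h\to0$, of normalized functions with
\[ \|(-h^2\Delta-1)u_h\|\le Ch/T. \]
\end{defn}

Rescaling $h$ shows that using central energies $E_h\to E_0$ in place of $1$ multiplies the constant by $\sqrt{E_0}$. By a diagonal argument, $\cC$ is lower semicontinuous and the width $(\cC(\mu)+o(1))h/T$ is achieved.

Write $\mu_M$ for the Liouville probability measure on $SM$ when $M\subset N$ is compact, connected and totally geodesic. Our results contain the following statement.

\begin{theorem*}
Let $N$ be hyperbolic. For an embedded $M\neq N$ one has $\cC(\mu_M)<2\pi$ if and only if $\dim M>n/2$, and $\cC(\mu_M)=3\pi/2$ if $\dim M=n-1\ge2$. Every invariant probability measure without full support satisfies $4\pi/3\le\cC(\mu)\le2\pi$.
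\end{theorem*}

We first review earlier work. The complete statements are in Section~\ref{s:results}.

\subsection{Quantum limits of eigenfunctions}
Rudnick and Sarnak \cite{RS} conjectured that in negative curvature the only quantum limit of eigenfunctions is the Liouville measure. Anantharaman \cite{An} proved that such limits have positive entropy, and Anantharaman--Nonnenmacher \cite{AN} obtained the lower bound $(n-1)/2$ on hyperbolic manifolds. Dyatlov--Jin \cite{DJ} proved full support on hyperbolic surfaces, using the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD}.

In higher dimensions Kim--Miller \cite{KM}, building on Cohen \cite{Co} and Athreya--Dyatlov--Miller \cite{ADM}, proved that the support contains $SM$ for some compact immersed totally geodesic $M$ of dimension at least two. None of these results excludes $\mu_M$ itself when $\dim M>n/2$.

\subsection{Quasimodes}
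Restrictions of this kind persist for widths $Ch/T$ with $C$ small; see \cite{An,DJ,Es}. In the other direction, Brooks \cite{Br} constructed quasimodes of such widths that scar on a closed geodesic of a hyperbolic surface. Eswarathasan--Nonnenmacher \cite{EN} treated hyperbolic closed orbits on any surface. In our normalization they obtained full concentration with constant $2\pi$ times the Lyapunov exponent. The result we improve is the following.

\begin{theo}[Eswarathasan--Silberman \cite{ES}]\label{t:ES}
Let $N$ be compact hyperbolic. Then $\cC(\mu_M)\le2\pi$ for every embedded compact totally geodesic $M$, and consequently $\cC(\mu)\le2\pi$ for every invariant probability measure $\mu$.
\end{theo}

\subsection{Results of this paper}\label{s:results}
Let $N$ be hyperbolic and let $M$ be embedded, of dimension $1\le m<n$. Fix a small tubular neighbourhood of $M$, the \emph{collar}. A geodesic $\gamma$ that lies in the collar for all large $|t|$ is asymptotic to $M$ in both directions. Parallel transport of the normal spaces of $M$ from $t=\pm\infty$ then gives two subspaces $E_\pm\subset\dot\gamma(0)^\perp$ of dimension $n-m$. Put
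\[ \vartheta(\gamma)=\max\{|e_+\cdot e_-|:\ e_\pm\in E_\pm,\ |e_\pm|=1\}. \]
We say that a sequence of long geodesic segments \emph{equidistributes} if their normalized length measures on $SN$ converge to $\mu_M$.

\begin{defn}\label{d:sigma}
A number $\sigma\in(0,1/3)$ is \emph{admissible} if there are $T_k\to\infty$ and geodesics $\gamma_k$ such that
\begin{enumerate}
\item $\gamma_k(t)$ lies in the collar for $|t|\ge(1-3\sigma)T_k/2$;
\item $\vartheta(\gamma_k)\le e^{-\sigma T_k}$;
\item the segments $\gamma_k[-T_k/2,T_k/2]$ equidistribute.
\end{enumerate}
Let $\sigma(M)\in[0,1/3]$ be the supremum of the admissible numbers, or $0$ if there are none.
\end{defn}

\begin{theo}\label{t:main}
Let $N$ be a compact hyperbolic $n$-manifold and $M$ a connected embedded compact totally geodesic submanifold of dimension $1\le m<n$. Then
\[ \cC(\mu_M)=\frac{2\pi}{1+\sigma(M)}. \]
Moreover:
\begin{enumerate}
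\item If $2m\le n$ then $\cC(\mu_M)=2\pi$.
\item If $2m>n$ then $3\pi/2\le\cC(\mu_M)<2\pi$.
\item If $m=n-1\ge2$ then $\cC(\mu_M)=3\pi/2$. In this case quasimodes of width $(3\pi/2+o(1))h/T$ converging to $\mu_M$ exist for all small $h$, so that the central energies may be prescribed.
\end{enumerate}
\end{theo}

The next theorem concerns the second assertion of Theorem~\ref{t:ES}.

\begin{theo}\label{t:support}
Let $N$ be a compact hyperbolic $n$-manifold.
\begin{enumerate}
\item Every invariant probability measure with $\supp\mu\ne SN$ satisfies $4\pi/3\le\cC(\mu)\le2\pi$.
\item If in addition $\mu(SM)=0$ for all compact immersed totally geodesic $M$ with $2\le\dim M<n$, then $\cC(\mu)=2\pi$.
\item If $n\ge3$ and two compact totally geodesic hypersurfaces $M_1,M_2$ meet orthogonally, then some $\mu$ supported in $SM_1\cup SM_2$ has $\cC(\mu)=4\pi/3$.
\end{enumerate}
\end{theo}

The extra hypothesis in (2) is empty on surfaces. Part (3) applies to the compact manifold covers of the right-angled dodecahedral orbifold. Part (1) has the following consequence, which strengthens \cite{KM}.

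\begin{cor}
On a compact hyperbolic manifold of any dimension, every quantum limit of eigenfunctions has full support. The same holds for quasimodes of width $Ch/T$ with $C<4\pi/3$.
\end{cor}

The upper bound of Theorem~\ref{t:ES} also has a version without any curvature hypothesis. Let $\lambda(\mu)=\inf_{L>0}L^{-1}\int\log\|d\phi^L\|\,d\mu$ be the mean top Lyapunov exponent.

\begin{theo}\label{t:general}
On any compact Riemannian manifold, $\cC(\mu)\le2\pi\lambda(\mu)$ whenever $\mu$ is a weak-$*$ limit of ergodic measures. By Sigmund's theorem \cite{Si}, this covers all invariant probability measures if the geodesic flow is Anosov.
\end{theo}

\subsection{Outline of the proof and further remarks}
A wavepacket that stays near a set for time $\tau T$ yields a quasimode with constant $2\pi/\tau$. This is the time averaging of Vergini--Schneider \cite{VS}, used in \cite{EN,ES} with $\tau=1$. We centre the packet away from $M$, on a geodesic with $E_+\perp E_-$. The coordinates that govern escape from $M$ in the future and in the past then commute to first order, so both can be squeezed. Curvature stops the squeezing at $h^{2/3}$, which gives $\tau=4/3$. Localization in different directions at different times also occurs in a cat map example in \cite{Ki}. These constructions occupy Sections~\ref{s:average} and~\ref{s:packet}.

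Section~\ref{s:reduce} reduces the lower bounds, with no loss in the constant, to an uncertainty principle on the sphere at infinity, in the framework of Dyatlov--Zahl \cite{DZ}. The difficulty is that a trajectory may make many excursions from $M$ and still spend almost all its time nearby. In Section~\ref{s:near} we use the curvature of the boundary spheres of the lifts of $M$ to reduce to one lift in each time direction. Section~\ref{s:away} treats trajectories that stay away from totally geodesic submanifolds. There we observe that Cohen's multiplier theorem involves only lines through one point, and that it suffices to apply it at most points. Section~\ref{s:positive} shows that $\sigma(M)>0$ when $2m>n$, and Section~\ref{s:proofs} assembles the proofs.

\begin{rem}
We do not evaluate the geometric exponent $\sigma(M)$ when $n/2<m<n-1$, and we do not optimize the mass of the partial scars in \cite{ES}. We prove no lower bounds for measures of full support. Positivity of $\cC$ at every measure other than the Liouville measure would imply the Rudnick--Sarnak conjecture for $N$.
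\end{rem}

\section{Coordinates at infinity}\label{s:coords}

Let $N=\Gamma\backslash\Hn$ with $\Hn\subset\R^{n,1}$, and put $d=n-1$. The letters $c,C$ denote positive constants, and $X(\delta)$ is the $\delta$-neighbourhood of a set $X$.

\subsection{Planes and their boundaries}
Fix finitely many compact immersed totally geodesic submanifolds of dimension less than $n$, and call their lifts \emph{planes}. A unit ball meets a bounded number of planes. Distinct lifts of an embedded $M$ are a positive distance apart, so their boundaries are disjoint. If $\pi_A$ is the projection onto the spacelike subspace $A^\perp\subset\R^{n,1}$, then $\sinh\dist(z,A)=|\pi_Az|$.

Given a base point $o$, identify $\partial\Hn$ with the unit sphere $\bS=S_o\Hn$. Let $\gamma_x$ be the ray from $o$ to $x\in\bS$, and let $d_A=\dist(o,A)$.

\begin{lem}\label{l:planes}
\begin{enumerate}
\item The sphere $\partial A$ has diameter at most $Ce^{-d_A}$.
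\item A ball of radius $e^{-k}$ in $\bS$ meets at most $C$ spheres $\partial A$ with $d_A\le k$.
\item If $\dist(\gamma_x(t),A)\le1$ then $\dist(x,\partial A)\le Ce^{-t}$.
\end{enumerate}
\end{lem}
\begin{proof}
A ray from $z$ making an angle at most $\pi/2$ with the outward radial direction ends within $Ce^{-\dist(o,z)}$ of the direction of $z$. Every ray in $A$ from the point nearest to $o$ is of this kind, and so is at least one ray in $A$ from any other point. This gives (1) and (3). For $x\in\partial A$ we have $\sinh\dist(\gamma_x(t),A)=e^{-t}\sinh d_A$. So all the planes in (2) meet one ball of bounded radius.
\end{proof}

\subsection{The charts of a geodesic}
Write a geodesic as $\gamma(t)=\frac12(e^t\xi_++e^{-t}\xi_-)$ with $\xi_\pm$ null, and let $V=\{\xi_+,\xi_-\}^\perp\cong\R^d$. The \emph{charts of $\gamma$} are the stereographic coordinates $p,q\in V$ given by
\[ x=[\xi_++2p+|p|^2\xi_-],\qquad y=[\xi_-+2q+|q|^2\xi_+]. \]
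Pairing these two null vectors gives
\begin{equation}\label{e:phase}
\log|x-y|^2=\log\big(1-2p\cdot q+|p|^2|q|^2\big)+\Theta_+(p)+\Theta_-(q),
\end{equation}
where we normalize $\Theta_-(0)=0$. On bounded sets, the charts and $\Theta_\pm$ are uniformly smooth as long as $\dist(o,\gamma(0))$ is bounded. If $\gamma(0)=o$ then $\Theta_-(q)=-\log(1+|q|^2)$.

Suppose $\gamma$ runs from $\partial A$ to $\partial B$. Then $E_-$ and $E_+$ are the projections of $A^\perp$ and $B^\perp$ to $V$, and $\partial B$ has the equation $2\pi_Bp+|p|^2\pi_B\xi_-=0$. So in the chart $p$, the set $\partial B$ is a sphere through $0$ with normal space $E_+$ and curvature
\begin{equation}\label{e:curv}
|\pi_B\xi_-|=2\sinh\dist(\gamma(0),B).
\end{equation}
The same holds for $\partial A$ and $E_-$ in the chart $q$.

\subsection{Equidistribution}
Let $m\ge2$. Then $\mu_M$ is ergodic, hence extremal among invariant measures. Therefore, if segments equidistribute, so do subsegments of proportional length.

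\begin{lem}\label{l:equi}
Let $B$ be a lift of $M$, $x_0\in\partial B$ and $t_2\ge t_1\ge d_B$. Suppose that the segments $\gamma_{x_0}[0,t_1]$ equidistribute along a sequence of such data. Let $x\in\partial B$ be random, with density at most $Re^{(m-1)t_1}$ and with $|x-x_0|\le Re^{-t_1}$, where $R$ is fixed. Then $\gamma_x[0,t_2]$ equidistributes in probability.
\end{lem}
\begin{proof}
For $t\le t_1$ the two rays are $O(e^{t-t_1})$ apart. For later times, let $z\in B$ be the point nearest to $\gamma_{x_0}(t_1)$. The law of $x$ is bounded by a constant times the visual measure of $\partial B$ from $z$. After moving $z$ into a fixed compact set by $\Gamma$, the law is bounded by a constant times one fixed visual measure. Birkhoff's theorem now applies to the rays from $z$ to $x$, which $\gamma_x$ approaches exponentially after time $t_1$.
\end{proof}

\section{Semiclassical preliminaries}\label{s:prelim}

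We use the standard calculus of \cite{Zw}. Extend $\phi^t$ homogeneously to $T^*N\setminus0$, and put
\[ P=\sqrt{-\Delta},\qquad U(t)=e^{-itP},\qquad a(t)=U(-t)\Op_h(a)U(t). \]
Projecting a quasimode to the spectral window $|hP-1|\le h^{1/2}$ changes it by $o(1)$. On that window $h^2P^2-1=(2+o(1))h(P-h^{-1})$. Hence $\cC(\mu)$ is also the best constant $C$ in
\begin{equation}\label{e:width}
T\|(P-h^{-1})u_h\|\le C/2,
\end{equation}
and we may assume that $u_h$ is so projected.

Let $N$ be hyperbolic. Fix $\zeta\in SN$, a lift of it based at $o$, and a small neighbourhood $\cO\subset T^*N$ of $\zeta$. By \cite[Lemma 4.7]{DZ} there are exact symplectic maps $\kappa_\pm:\cO\to T^*(\R_+\times\bS)$ sending a covector to a point above $(w,x_\pm)$. Here $w\in(1/2,2)$ is its length, and $x_\pm$ are the forward and backward endpoints of its geodesic. The fibres correspond to weak stable, respectively weak unstable, leaves, and $\kappa_\pm(\zeta)$ lie in the zero section. Let $\cU_\pm$ be Fourier integral operators quantizing $\kappa_\pm$, microlocally unitary on $\cO$. We quote the following from \cite[Section 3 and Lemma 4.9]{DZ} and \cite[Appendix A]{DJ}.

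\begin{prop}\label{p:DZ}
Let $Q$ be a pseudodifferential operator microsupported in $\cO$, and let $\rho<1$.
\begin{enumerate}
\item We have $\cU_+Q\,\cU_-^*=\cA\cB+O(h^\infty)$. Here $\cA$ is a compactly microlocalized pseudodifferential operator, and $\cB$ acts for each $w$ by
\[ \cB g(x)=h^{-d/2}\int_\bS|x-y|^{2iw/h}\chi_0(x,y)g(y)\,dy, \]
with $\chi_0$ smooth and supported off the diagonal. It is uniformly bounded on $L^2(\bS)$.
\item Fix a sign, and let $a\in C_c^\infty(T^*N\setminus0)$ and $0\le\pm t\le\rho T$. Modulo $O(h^c)$ in norm, uniformly in $t$, the operators $a(t)$ commute with one another and with ordinary pseudodifferential operators, and
\[ \cU_\pm a(t)Q=\Op_h\big((\psi\cdot a\circ\phi^t)\circ\kappa_\pm^{-1}\big)\,\cU_\pm Q. \]
Here $\psi\in C_c^\infty(\cO)$ equals $1$ near the microsupport of $Q$, and the right side uses the left quantization.
\end{enumerate}
\end{prop}

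By Schur's test, the left quantization of a compactly supported symbol is bounded in terms of finitely many fibre derivatives. For the same reason its commutator with a Lipschitz function $f$ is $O(h\operatorname{Lip}f)$. Now put
\[ \bar A_\pm=\frac1T\int_0^{\rho T}a(\pm t)\,dt,\qquad \bar a_\pm(w,x)=\frac1T\int_0^{\rho T}a(\pm w\dot\gamma_x(t))\,dt. \]
The functions $\bar a_\pm$ have Lipschitz constant $O(h^{-\rho})$, so they commute with $\cA$ up to $o(1)$. The classical time average of $a$ differs from $\bar a_\pm$ by $O(1/T)$, together with all fibre derivatives. Indeed, derivatives along the contracted leaves decay exponentially, and derivatives along the flow integrate to boundary terms. Thus
\begin{equation}\label{e:mult}
\cU_\pm\bar A_\pm Q=\bar a_\pm\,\cU_\pm Q+o(1).
\end{equation}

\section{Time averaging and the proof of Theorem \ref{t:general}}\label{s:average}

In this section $N$ is any compact Riemannian manifold. By averaging over the central energy we avoid estimating the self-interference of a packet.

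\begin{lem}\label{l:average}
Let $\rho>0$, let $\nu$ be a probability measure on $SN$, and let $v_h$ be normalized functions with
\[ \frac1{2\rho T}\int_{-\rho T}^{\rho T}\langle a(t)v_h,v_h\rangle\,dt\to\nu(a)\qquad\text{for all }a\in C_c^\infty(T^*N\setminus0). \]
Then $\cC(\mu)\le\pi/\rho$ for some $\mu$ supported in $\supp\nu$. If $\nu$ is ergodic, one may take $\mu=\nu$.
\end{lem}
\begin{proof}
Let $\chi(s)=\cos(\pi s/2\rho)$ on $[-\rho,\rho]$, extended by zero. For $\omega\in\R$ put
\begin{equation}\label{e:ansatz}
u_\omega=\int\chi(t/T)e^{it\omega}U(t)v_h\,dt.
\end{equation}
Then $iT(P-\omega)u_\omega$ is the same integral with $\chi'$ in place of $\chi$. Plancherel's theorem gives, for any bounded operator $Q$,
\begin{gather*}
\int\|Qu_\omega\|^2d\omega=2\pi\int\chi(t/T)^2\|QU(t)v_h\|^2dt,\\
T^2\int\|(P-\omega)u_\omega\|^2d\omega=\Big(\frac\pi{2\rho}\Big)^2\int\|u_\omega\|^2d\omega.
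\end{gather*}

Suppose $\nu$ is ergodic. Fix $\eps>0$ and real symbols $a_1,\dots,a_J$. Set
\begin{equation}\label{e:Qj}
Q_j=\Op_h(a_j^L)-\nu(a_j),\qquad a^L=\frac1L\int_0^La\circ\phi^t\,dt.
\end{equation}
By the mean ergodic theorem, for large $L$ and then small $h$ we have $\sum_j\int\|Q_ju_\omega\|^2d\omega\le\eps^2\int\|u_\omega\|^2d\omega$. So for some $\omega$ the function $u=u_\omega/\|u_\omega\|$ is defined and satisfies
\[ T^2\|(P-\omega)u\|^2+\eps^{-1}\sum_j\|Q_ju\|^2\le(\pi/2\rho)^2+2\eps. \]
In particular $U(t)u=e^{-it\omega}u+O(L/T)$ for $0\le t\le L$. By Egorov's theorem,
\[ \langle\Op_h(a_j)u,u\rangle=\langle\Op_h(a_j^L)u,u\rangle+o(1)=\nu(a_j)+O(\sqrt\eps)+o(1). \]
A diagonal sequence therefore has quantum limit $\nu$. This forces $h\omega\to1$, and replacing $h$ by $1/\omega$ gives \eqref{e:width} with $C=\pi/\rho+o(1)$.

For general $\nu$, use $Q_j=1-\Op_h(a_j)$, where $a_j=1$ on $\supp\nu$ and the supports of the $a_j$ shrink to that set.
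\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Since $\cC$ is lower and $\lambda$ is upper semicontinuous, we may assume $\mu$ ergodic. Fix $\lambda'>\lambda(\mu)$ and $0<\delta'<\delta<1/2$. Choose $L$ and $\eps>0$ so that $\phi^L$ is ergodic and $\eps+\int\log\|d\phi^{\pm L}\|\,d\mu<\lambda'L$. Let $v_h$ be a coherent state at a $\mu$-typical point $\zeta$. Put
\[ \zeta_j=\phi^{jL}\zeta,\qquad r_0=h^\delta,\qquad r_{j+1}=e^\eps\|d\phi^L(\zeta_j)\|\,r_j. \]
By Birkhoff's theorem, $h^\delta\le r_j\le Ch^{\delta-\delta'}$ for $0\le jL\le\delta'T/\lambda'$.

Take cutoffs $b_j$, bounded in the symbol class $S_\delta$, equal to $1$ on $B(\zeta_j,r_j)$ and supported in $B(\zeta_j,e^{\eps/2}r_j)$. Egorov's theorem for the fixed time $L$ gives, uniformly in $j$,
\[ (1-\Op_h(b_{j+1}))U(L)\Op_h(b_j)=O(h^\infty). \]
Iterating $O(T)$ times, we get $(1-\Op_h(b_j))U(jL)v_h=O(h^\infty)$. The same holds for negative times. So $\langle a(t)v_h,v_h\rangle=a(\phi^t\zeta)+o(1)$ uniformly for $|t|\le\delta'T/\lambda'$. Lemma~\ref{l:average} gives $\cC(\mu)\le\pi\lambda'/\delta'$. Let $\delta'\to1/2$ and $\lambda'\to\lambda(\mu)$.
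\end{proof}

\section{Propagation of a Gaussian wavepacket between two planes}\label{s:packet}

\subsection{The squeezed state}
Fix $1/2<\rho_-<\rho_+<\rho<3/4$. Let $\gamma=\gamma_h$ be geodesics from $\partial A$ to $\partial B$, where the planes may depend on $h$, such that $\dot\gamma(0)\to\zeta$ and
\begin{equation}\label{e:data}
\vartheta(\gamma)\le h^{2\rho-1},\qquad \sinh\dist(\gamma(0),A),\ \sinh\dist(\gamma(0),B)\le Ch^{3\rho-2}.
\end{equation}
We use the operators $\cU_\pm$ attached to $\zeta$ and the charts of $\gamma$.

Split $V=E_1\oplus E_2\oplus E_3$ orthogonally, where $E_1=E_-$ and $E_2$ is the projection of $E_+$ to $E_-^\perp$. Choose unit vectors $e_1\in E_1$ and $e_2\in E_2$. With $\delta=h^\rho$ and $\ell=h^{1-\rho}$, put
\begin{gather*}
G(q)=\exp\Big(-\frac{|q_1|^2}{\delta^2}-\frac{|q_2|^2+|q_3|^2}{\ell^2}+\frac{i|q_3|^2}h\Big),\\
g_0(q)=e^{2ih^{\rho_+}e_2\cdot q/h}\,G(q-h^{\rho_-}e_1),\qquad
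g(w,q)=\hat\varphi\Big(\frac{w-1}h\Big)e^{-iw\Theta_-(q)/h}g_0(q).
\end{gather*}
Here $\varphi\ge0$ is a fixed bump function rescaled to a small interval $(-\eps_1,\eps_1)$, with $\|\varphi\|_{L^2}=1$. Cut off the negligible tails of $g$, normalize it, and set $v=\cU_-^*g$. This state is microlocalized on the arc $\{\phi^t\zeta:|t|\le\eps_1\}\subset\cO$.

Let $\bP_-$ and $\bP_+$ be the probability measures with densities proportional to $|g_0(q)|^2$ and $|\int e^{-2ip\cdot q/h}g_0(q)\,dq|^2$. Both are Gaussian. The first has centre $h^{\rho_-}e_1$ and widths comparable to $(\delta,\ell,\ell)$. The second has centre $h^{\rho_+}e_2$ and widths comparable to $(\ell,\delta,\ell)$.

\begin{lem}\label{l:dominate}
For bounded functions $f$ on $\bS$ with Lipschitz constant $O(h^{-\rho})$,
\[ \|f\,\cU_\pm v\|\le C\|f\|_{L^2(\bP_\pm)}+O(h^c). \]
Outside sets of $\bP_\pm$-measure $O(h^\infty)$, we have $\dist(p,\partial B)\sim h^{\rho_+}$ and $\dist(q,\partial A)\sim h^{\rho_-}$.
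\end{lem}
\begin{proof}
For the sign $-$ the first claim is immediate. For the sign $+$ we have $\cU_+v=\cA\cB g+O(h^\infty)$ and $[f,\cA]=O(h^c)$, so it suffices to compute $\cB g$.

In \eqref{e:phase} the term $\Theta_-$ is cancelled by the corresponding factor of $g$. The remaining phase has $q$-gradient comparable to $|p|$, and higher $q$-derivatives $O(|p|)$. Each derivative of $g_0$ costs $\ell/h$. So integration by parts makes $\cB g$ negligible for $|p|\ge h^{-\eps}\ell$. For $|p|,|q|\le h^{-\eps}\ell$ the phase is $\Theta_+(p)-2p\cdot q+O(h^{-4\eps}\ell^4)$. Since $\rho<3/4$, the error is $O(h^{1+c})$ for small $\eps$, together with its rescaled derivatives. Expanding the amplitude in a Fourier series in the rescaled variables, we may drop this error and freeze the amplitude at a cost $O(h^c)$ in $L^2$. As $w-1=O(h^{1-\eps})$, what remains is the Fourier transform defining $\bP_+$.

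For the second claim, with overwhelming probability $|p|\le T\ell$ and $p_2=h^{\rho_+}e_2+O(T\delta)$. By \eqref{e:curv} and \eqref{e:data}, in the ball $|p|\le T\ell$ the sphere $\partial B$ deviates from $E_2^\perp$ by at most
\[ C\big(\vartheta T\ell+h^{3\rho-2}T^2\ell^2\big)=O(T^2\delta)=o(h^{\rho_+}). \]
The argument for $q$ is the same.
\end{proof}

\begin{prop}\label{p:upper}
If $\sigma$ is admissible then $\cC(\mu_M)\le2\pi/(1+\sigma)$. In the setting of Theorem~\ref{t:support}(3), some $\mu$ supported in $SM_1\cup SM_2$ has $\cC(\mu)\le4\pi/3$.
\end{prop}
\begin{proof}
For the first claim take $h=e^{-T_k}$ and $\rho=(1+\sigma)/2$. Suitable lifts of a subsequence of the $\gamma_k$ satisfy \eqref{e:data}. Note that $\vartheta<1$ forces $2m>n$, so $m\ge2$.

Let $x$ have law $\bP_+$, and let $x^*\in\partial B$ be the nearby point with the same projection to $E_+^\perp$. By Lemma~\ref{l:dominate}, the rays to $x$ and $x^*$ stay $o(1)$ apart until time $\rho_-T$. The law of $x^*$ has density $O(\ell^{1-m})$, and it is concentrated in $|p|\le R\ell$ up to an error tending to zero as $R\to\infty$. By Lemma~\ref{l:equi} with $t_1=(1-\rho)T$, the segment $\gamma_x[0,\rho_-T]$ equidistributes in probability. The same holds for $\bP_-$.

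By \eqref{e:mult} and Lemma~\ref{l:dominate}, the state $v$ satisfies the hypothesis of Lemma~\ref{l:average} with $\rho_-$ and $\nu=\mu_M$. Let $\rho_-\to\rho$.

For the second claim let $\gamma$ lie in the intersection of two orthogonal lifts. All the left sides in \eqref{e:data} vanish, so any $\rho<3/4$ is allowed. By Lemma~\ref{l:dominate}, any limit $\nu$ of the time averages is supported in $SM_1\cup SM_2$. Apply Lemma~\ref{l:average}, let $\rho_-\to3/4$, and use lower semicontinuity.
\end{proof}

\subsection{Hypersurfaces}
\begin{prop}\label{p:hyper}
If $m=n-1\ge2$ then $\sigma(M)=1/3$. Quasimodes of width $(3\pi/2+o(1))h/T$ converging to $\mu_M$ exist for all small $h$.
\end{prop}
\begin{proof}
\emph{The geodesic.} Take two distinct lifts $A,B$. In a suitable half-space model their boundaries are the spheres $|y|=1$ and $|x|=R>1$ in $\R^d$. Up to scale, parallel transport along the geodesic from $y$ to $x$ is the reflection in $(x-y)^\perp$. So the inner product of the transported outward unit normals is $-1$ for $x=Ry$ and $+1$ for $x=-Ry$. Since $d\ge2$, it vanishes for some pair $(x,y)$. For almost every rotation of this pair, both rays of the geodesic $\gamma$ equidistribute. Since $\vartheta(\gamma)=0$, every $\sigma<1/3$ is admissible.

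Parametrize $\gamma$ so that $\gamma(0)$ lies on no lift of $M$. Fix $1/2<\rho'<\rho_-<\rho_+<\rho<2/3$ and construct $v$ for every small $h$.

\emph{Distant overlaps.} We claim that there is a constant $C_2$ such that
\begin{equation}\label{e:overlap}
\langle\Op_h(a)U(t)v,U(t')v\rangle=O(h^c)\quad\text{if }|t|,|t'|\le\rho'T,\ |t-t'|\ge C_2.
\end{equation}
Call the three times $0$ and $t_\pm=\pm(\rho_\pm T-C_1)$ \emph{marked}, where $C_1$ is large. Consider a geodesic through $\cO$ whose forward endpoint is as in Lemma~\ref{l:dominate}. At time $0\le t\le t_+$ its distance to $B$ is comparable to $e^th^{\rho_+}$, up to an error $O(e^{-t})$. The analogous statement holds in the past.

So there are a constant $C_2$ and a cutoff $\theta\in C^\infty(N)$ near $M$ with the following property. Along these geodesics $\theta=0$ at the marked times, and $\theta=1$ at the times in $[t_-,t_+]$ that are at least $C_2$ from all marks. By Proposition~\ref{p:DZ}(2) and Lemma~\ref{l:dominate}, $\theta U(t)v=O(h^c)$ at times of the first kind, and $(1-\theta)U(t)v=O(h^c)$ at times of the second kind.

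Given $t<t'$ as in \eqref{e:overlap}, there is a shift $|s|\le0.9T$ such that $t+s$ and $t'+s$ are one of each kind. If $t'-t\le T/2$, shift $t$ to $0$. Otherwise shift $t'$ to $t_+$ or $t$ to $t_-$; one of these works because $\rho_+\ne\rho_-$. Since $a(-s)$ commutes with $\theta$ up to $O(h^c)$, the claim follows.

\emph{Nearby overlaps.} Put $k(t)=e^{it/h}\langle U(t)v,v\rangle$. As $\zeta$ is not periodic, $k(t)=O(h^\infty)$ for $3\eps_1\le|t|\le C_2$. Microlocally on $\cO$ we have $\cU_-P=h^{-1}w\,\cU_-+O(1)$. Duhamel's formula then gives, for $|t|\le3\eps_1$,
\[ k(t)=\int\varphi(s)\varphi(s+t)\,ds+O(|t|)+o(1). \]
Hence $k_0=\int_{-C_2}^{C_2}k(t)\,dt$ equals $(\int\varphi)^2+O(\eps_1^2)+o(1)$. This is at least $c\eps_1$ when $\eps_1$ is small.

\emph{The quasimode.} Define $u$ by \eqref{e:ansatz} with $\omega=1/h$ and with $\rho'$ in place of $\rho$. By \eqref{e:overlap},
\[ \|u\|^2=k_0T\|\chi\|^2+O(1),\qquad T^2\|(P-h^{-1})u\|^2=k_0T\|\chi'\|^2+O(1). \]
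For the operators \eqref{e:Qj} it also gives $\|Q_ju\|^2\le2C_2\int_{-\rho'T}^{\rho'T}\|Q_jU(t)v\|^2dt+o(1)$. As in Lemma~\ref{l:average}, $u/\|u\|$ has quantum limit $\mu_M$ and satisfies \eqref{e:width} with $C=\pi/\rho'+o(1)$. Let $\rho'\to2/3$ slowly.
\end{proof}

\section{From narrow quasimodes to an uncertainty principle}\label{s:reduce}

In Sections~\ref{s:reduce}--\ref{s:away} we fix $\rho\in(1/2,1)$. For $X,Y\subset\bS$ put
\[ \cN(X,Y)=\|1_X\cB1_Y\|_{L^2(\bS)\to L^2(\bS)}. \]
All estimates are uniform in $w\in[1/2,2]$, and remain true with the roles of $X$ and $Y$ exchanged.

\subsection{Damping}
The first lemma is a continuous relative of the Haagerup--de la Harpe inequality for nilpotent contractions \cite{HH}.

\begin{lem}\label{l:fejer}
Given $0\le\omega<\pi/\tau$, there is $c_0>0$ with the following property. Let $H$ be self-adjoint, $W\ge0$ bounded, and $\|u\|=1$. If $\|Hu\|\le\omega$ and $\|Wu\|\le c_0$, then $\|e^{-\tau(iH+W)}u\|\ge c_0$.
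\end{lem}
\begin{proof}
Put $G=iH+W$ and $f(s)=\operatorname{Re}\langle e^{-|s|G}u,u\rangle$. This function is positive definite, by Sz.-Nagy's dilation theorem. For $s>0$ we have $|f'|\le\|Gu\|$ and $|f''|\le\|Gu\|\|G^*u\|$. Also $f'(0+)=-\langle Wu,u\rangle$.

If the lemma fails, a limit of such functions is continuous and positive definite, vanishes for $|s|\ge\tau$, and satisfies $f(0)=1$ and $f(s)\ge1-\omega^2s^2/2$. The numbers $f(j\tau/k)$ are then the coefficients of a nonnegative trigonometric polynomial of degree $k-1$. Fej\'er's inequality gives $f(\tau/k)\le\cos(\pi/(k+1))$. Letting $k\to\infty$ yields $\omega\tau\ge\pi$, a contradiction.
\end{proof}

\begin{prop}\label{p:reduce}
Suppose $\cC(\mu)<\pi/\rho$. There is $c_1>0$ such that, for every smooth $b\ge0$ on $SN$ with $\|b\|_{L^2(\mu)}<c_1$, the sets
\[ X=\Big\{x:\int_0^{\rho T}b(\dot\gamma_x)\,dt\le \frac T{c_1}\Big\},\qquad Y=\Big\{y:\int_0^{\rho T}b(-\dot\gamma_y)\,dt\le \frac T{c_1}\Big\} \]
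satisfy $\cN(X,Y)\ge c_1$ for arbitrarily small $h$. This holds for some $w$ and for some pair $(o,\chi_0)$ from a finite list independent of $b$.
\end{prop}
\begin{proof}
Extend $b$ homogeneously to $1/2\le w\le2$ and cut it off outside. Take $W=\Op_h(b)+O(h)$ with $W\ge0$. By \eqref{e:width}, Lemma~\ref{l:fejer} applies to quasimodes converging to $\mu$, with $H=T(P-h^{-1})$ and $\tau=2\rho$.

Up to a phase, $e^{-\tau(iH+W)}$ equals $U(\rho T)ZU(\rho T)$, where $Z$ is the time-ordered exponential of $-T^{-1}U(-t)WU(t)$ over $|t|\le\rho T$. Its Dyson series converges uniformly in $h$. So Proposition~\ref{p:DZ}(2) gives $Z=e^{-\bar B_+}e^{-\bar B_-}+o(1)$, where $\bar B_\pm$ are the time averages associated with $b$.

Insert a microlocal partition of unity $\sum Q_i^2$ near $SN$, subordinate to sets $\cO$. It commutes with both factors up to $o(1)$. By \eqref{e:mult} and Proposition~\ref{p:DZ}(1),
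\[ c_0\le C\max_i\sup_w\|e^{-\bar b_+}\cB e^{-\bar b_-}\|+o(1), \]
with $C$ independent of $b$. Outside $X$ and $Y$ the respective weights are at most $e^{-1/c_1}$. The claim follows for small $c_1$.
\end{proof}

\subsection{Localization and linearization}
The next two lemmas are variants of arguments in \cite[Section 4]{BD}. We need versions that lose no power of $h$.

\begin{lem}\label{l:local}
For $h\le\ell\le1$ we have $\cN(X,Y)^2\le C\sup_J\cN(X(h/\ell),Y\cap J)$, where $J$ runs over balls of radius $\ell$. Consequently, if $\alpha,\beta\ge h$ and $\alpha\beta\le h$, then
\begin{equation}\label{e:boxes}
\cN(X,Y)^4\le C\sup_{I,J}\cN\big(X(\alpha)\cap I,\ Y(\beta)\cap J\big),
\end{equation}
where the balls $I$ and $J$ have radii $h/\beta$ and $2h/\alpha$.
\end{lem}
\begin{proof}
Partition $Y$ into sets $Y_j\subset B(y_j,\ell)$ with $\ell$-separated centres. Choose $1_X\le\psi\le1_{X(h/\ell)}$ with $|\partial^k\psi|\le C_k(\ell/h)^k$. Put $S_j=\psi\cB1_{Y_j}$ and $\eps=\sup\|S_j\|$.

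Suppose $|y_j-y_k|=D\ell$ with $D\ge10$. In the integral defining the kernel of $S_j^*S_k$, the $x$-gradient of the phase has size at least $cD\ell$, and its higher $x$-derivatives are $O(D\ell)$. Integrating by parts $2d$ times gives an amplitude that is $O(D^{-2d})$, together with its derivatives in $(y/\ell,y'/\ell)$. Expand it in a Fourier series in these variables, and use the boundedness of operators of the form $\cB$. This gives $\|S_j^*S_k\|\le CD^{-2d}$.

We also have $\|S_j^*S_k\|\le\eps^2$ for all $j,k$. Therefore
\[ \Big\|\sum_j S_j\Big\|^2\le\sup_j\sum_k\|S_j^*S_k\|\le C\eps. \]
Applying this in each variable gives \eqref{e:boxes}.
\end{proof}

\begin{lem}\label{l:linear}
Let $X\subset B(x_0,\ell_1)$ and $Y\subset B(y_0,\ell_2)$, where $\ell_1,\ell_2=o(1)$ and $\ell_1\ell_2\le Ch^{1/2}$. View these sets in the charts of the geodesic from $y_0$ to $x_0$, with time origin nearest to $o$. Then
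\[ \cN(X,Y)\le C\|1_X\cF1_Y\|,\qquad \cF g(p)=h^{-d/2}\int e^{-2iwp\cdot q/h}g(q)\,dq. \]
Moreover, the following hold in these charts.
\begin{enumerate}
\item[(a)] Suppose $X$ is within $\alpha$ of a sphere or a proper affine subspace, and $Y$ is within $\beta\le R$ of a sphere of radius at most $R$. Then $\cN(X,Y)^2\le C\alpha\sqrt{R\beta}/h$.
\item[(b)] Suppose $X$ is within $\alpha$ of $e^\perp$ and $Y$ is within $\beta$ of $e'^\perp$, for unit vectors $e,e'$. Then $\cN(X,Y)^2\le C\alpha\beta/(h|e\cdot e'|)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $|x_0-y_0|\ge c$, since otherwise $\cN=0$. In \eqref{e:phase} the terms $\Theta_\pm$ do not affect the norm. The logarithm differs from $-2p\cdot q$ by $O(\ell_1^2\ell_2^2)=O(h)$, together with all derivatives in $(p/\ell_1,q/\ell_2)$. Absorb the difference into the amplitude and expand in a Fourier series. This gives the first claim.

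For (a) we use the Mizohata--Takeuchi inequality for radial weights \cite{BRV,CS}. For a hypersphere $S$ with area measure $dS$ and a radial weight $F\ge0$, it states that
\[ \int|\widehat{f\,dS}|^2F\le C\Big(\sup_{\text{lines }l}\int_lF\Big)\|f\|^2_{L^2(S)}. \]
By scaling and translation, the constant does not depend on the radius of $S$ or on the two centres. For $d=1$ the inequality is trivial. Now $Y$ lies in a spherical shell that meets every line in length $O(\sqrt{R\beta})$. The set $X$ lies in a shell of thickness $2\alpha$, or in a limit of such shells. Integrate over the spheres of the latter shell and use Cauchy--Schwarz.

For (b), enlarge $X$ to the slab $|p\cdot e|\le\alpha$. Then $\cF^*1_X\cF$ acts separately on each line parallel to $e$, with kernel $O(\alpha/h)$. Each such line meets $Y$ in length at most $2\beta/|e\cdot e'|$.
\end{proof}

\subsection{Averaging over scales}
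Let $\cI=[(1-\rho)T,\rho T]$, an interval symmetric under $s\mapsto T-s$. We say that sets $X=X_h\subset\bS$ \emph{follow} a closed set $K\subset SN$ if, for every neighbourhood $K'$ of $K$,
\[ \sup_{x\in X}\big|\{s\in\cI:\dot\gamma_x(s)\notin K'\}\big|=o(T). \]

\begin{lem}\label{l:scales}
Let $\Pi(s),G(s)\subset\bS$ satisfy $\cN(\Pi(T-s),G(s))\le\eps$ for $s\in\cI$. Suppose that $|\{s\in\cI:x\notin\Pi(s)\}|=o(T)$ uniformly in $x\in X$. Put $F(y)=T^{-1}|\{s\in\cI:y\in G(s)\}|$. Then for $\eta>0$,
\[ \cN(X,\{F\ge\eta\})\le(\eps+o(1))/\eta. \]
\end{lem}
\begin{proof}
For unit vectors $f,g$ with $f$ supported in $X$,
\[ |\langle\cB Fg,f\rangle|\le\frac1T\int_\cI\big(\eps+C\|(1-1_{\Pi(T-s)})f\|\big)\,ds\le\eps+o(1), \]
by Cauchy--Schwarz and Fubini. Now divide by $F$ on the set $\{F\ge\eta\}$.
\end{proof}

\section{Uncertainty near totally geodesic submanifolds}\label{s:near}

Let $\Sigma$ be the union of the unit tangent bundles of the finitely many submanifolds of Section~\ref{s:coords}. For large $L$ and $s\in\cI$ define
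\[ \Pi(s)=\bigcup_{d_B\le s-L}\partial B(e^{-s-L}),\qquad
G(s)=\bigcup_{\substack{L\le d_A\le s-L\\ 2s-d_A\le\rho T}}\partial A(e^{d_A-2s}). \]
Informally, $x\in\Pi(s)$ means that $\gamma_x$ is visiting a plane at time $s$. The condition $y\in G(s)$ means that $s$ falls in the first half of such a visit.

\begin{lem}\label{l:half}
For $s\in\cI$ and $h<h_0(L)$ we have $\cN(\Pi(T-s),G(s))\le Ce^{-cL}$, with $c,C$ independent of $L$.
\end{lem}
\begin{proof}
Put $s'=T-s$, $\alpha=e^{-s'-L}$ and $\ell=h/\alpha=e^{L-s}$. By Lemmas~\ref{l:local} and~\ref{l:planes}(2), it suffices to bound $\cN(X,Y)$ for
\[ X=\bigcup_{d_B\le s'-L}\partial B(2\alpha),\qquad Y=J\cap\partial A(\beta),\qquad\beta=e^{d_A-2s}. \]
Here $J$ is a ball of radius $\ell$, and $A$ is one of the planes defining $G(s)$.

Put $k_j=\log(\beta/h)+j$, so that $(1-\rho)T\le k_0\le s'-L$. Let $X_0$ be the part of $X$ coming from planes with $d_B\le k_0$. For $j\ge1$ let $X_j$ be the part coming from $k_j-1<d_B\le k_j$. Only indices with $k_j\le s'-L+1$ occur.

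Localize $X_j$ to balls of radius $e^{-k_j}$ by Lemma~\ref{l:local}. By Lemma~\ref{l:planes}(2) we are left with a single plane $B$, at the price of thickening $Y$ by $he^{k_j}\le\ell$. The product of the two radii is at most
\[ Ce^{-k_0}\ell=Che^{L+s-d_A}\le Ce^Lh^{1-\rho/2}\le h^{1/2}. \]
So Lemma~\ref{l:linear} applies.

Since $d_A\ge L$, Lemma~\ref{l:planes}(1) shows that $\partial A$ has radius $O(e^{-d_A})$ in its chart. For $j=0$, part (a) bounds the squared norm of each piece by
\[ C\alpha\sqrt{e^{-d_A}\beta}/h=Ce^{-L}. \]
For $j\ge1$ the sphere $\partial B$ has radius $O(e^{-k_j})$. Part (a), with the roles of the two sets exchanged, gives the bound
\[ Ce^{k_j}\sqrt{e^{-k_j}\alpha}=Ce^{(k_j-s'-L)/2}. \]
These numbers form a geometric sequence with largest term $O(e^{-L})$. Each $\cN(X_j,Y)$ is bounded by a constant times the fourth root of the corresponding number. Summing over $j$ proves the lemma.
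\end{proof}

\begin{prop}\label{p:near}
Suppose that, along a sequence $h\to0$, the sets $X,Y$ follow $\Sigma$ and $\cN(X,Y)\ge c_1>0$.
\begin{enumerate}
\item We have $\rho\le3/4$.
\item If $\Sigma=SM$ with $M$ embedded, then $\rho\le2/3$ and $2m>n$.
\item If moreover the segments $\gamma_x[0,\rho T]$ equidistribute uniformly for $x\in X\cup Y$, then $2\rho-1\le\sigma(M)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Reduction to one plane for each ray.} Put $\sigma=2\rho-1$ and fix a small $\eta\in(0,\sigma/10)$. By Lemma~\ref{l:planes}(3), if $\dot\gamma_x(s)$ is close enough to $\Sigma$, depending on $L$, then $x\in\Pi(s)$. Apply Lemmas~\ref{l:half} and~\ref{l:scales} in each variable, with $L$ large. Removing the set $\{F\ge\eta\}$ from both $X$ and $Y$, we still have $\cN(X,Y)\ge c_1/2$.

Fix a remaining point $y$, and put
\[ b_A=\min\big(-\log\dist(y,\partial A),\ \rho T\big),\qquad I_A=[d_A+L,\ b_A-L]. \]
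The intervals $I_A$ cover $\cI$ up to measure $o(T)$. If $d_A\ge L$ and $s\in\cI$ lies in the first half of $I_A$, then $y\in G(s)$. A finite union of intervals has at most twice the measure of the union of their first halves. So the $I_A$ contained in $\cI$ cover a set of measure less than $2\eta T$.

Hence some $I_A$ contains the left endpoint $(1-\rho)T$ and has $b_A\ge(\rho-3\eta)T$. For this plane, either $d_A<L$ or $(d_A+b_A)/2\le(1-\rho+\eta)T$. We conclude that
\begin{equation}\label{e:structure}
X,Y\subset\bigcup_{d_A\le d_*}\partial A(\delta),\qquad \delta=h^{\rho-3\eta},\quad d_*=\max\big(L,(2-3\rho+5\eta)T\big).
\end{equation}
If $\rho>2/3$ and $\eta$ is small then $d_*=L$. In that case only finitely many planes occur, independently of $h$.

\emph{The case $\rho>3/4$.} Take $\eta$ so small that $\rho-3\eta>3/4$. We show that $\cN(\partial B(\delta),\partial A(\delta))\to0$ for any two fixed planes, which is a contradiction. Put $\kappa=T\delta h^{-1/2}$, and split $\partial B(\delta)$ according to whether the distance to $\partial A$ exceeds $\kappa$.

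On the near part use \eqref{e:boxes} with $(\alpha,\beta)=(\kappa,\delta)$, and recentre both balls on $\partial A$. In the two charts $\partial A$ is then the same linear subspace. Lemma~\ref{l:linear}(b) bounds the squared norm of each piece by $C\kappa\delta/h$, which tends to $0$.

On the far part use \eqref{e:boxes} with $(\alpha,\beta)=(\delta,h^{3/2}/\delta)$. The ball $I$ has radius $\kappa/T$, so its centre is at distance at least $\kappa/2$ from $\partial A$. Thus $\partial A$ has radius $O(1/\kappa)$ in its chart. Lemma~\ref{l:linear}(a) gives the bound $C\delta\sqrt{\beta/\kappa}/h=CT^{-1/2}$. This proves (1).

From now on $\Sigma=SM$ with $M$ embedded. We use \eqref{e:boxes} with $\alpha=\beta=\delta$, so that the balls have radius $O(\ell)$, where $\ell=h/\delta\le h^{1/4}$.

\emph{The case $2/3<\rho\le3/4$.} Take $\rho-3\eta>2/3$. If $A=B$, Lemma~\ref{l:linear}(b) gives the bound $C\delta^2/h$ as above. If $A\ne B$, the two spheres are a fixed distance apart, and Lemma~\ref{l:linear}(a) gives $C\delta^{3/2}/h$. Both tend to $0$, a contradiction.

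\emph{The case $\rho\le2/3$.} Now $d_*=((1-3\sigma)/2+5\eta)T$. One checks that $\ell\le e^{-d_*}$ and $e^{d_*}\ell^2\le\delta$. By Lemma~\ref{l:planes}(2), each ball involves boundedly many planes. So for some pair of balls and some planes $A,B$, the corresponding piece has norm at least $c$.

Recentre the balls at points $x_0\in\partial B$ and $y_0\in\partial A$ lying within $\delta$ of $X$ and $Y$ respectively. Let $\gamma$ be the geodesic from $y_0$ to $x_0$. By \eqref{e:curv}, the two localized sets lie within $C\delta$ of $E_+^\perp$ and $E_-^\perp$. Lemma~\ref{l:linear}(b) therefore forces
\[ \vartheta(\gamma)\le C\delta^2/h\le e^{-(\sigma-7\eta)T}. \]
In particular $E_+\cap E_-=0$. So $2(n-m)\le n-1$, which proves (2).

The geodesic $\gamma$ lies in the collar for $|t|\ge d_*+C$, and $d_*+C\le(1-3(\sigma-7\eta))T/2$. Since $\delta=o(h^{1/2})$, the two halves of $\gamma[-T/2,T/2]$ track rays to points of $X$ and $Y$. Under the hypothesis of (3) they equidistribute. Thus $\sigma-7\eta$ is admissible for every small $\eta$.
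\end{proof}

\section{Uncertainty away from totally geodesic submanifolds}\label{s:away}

Let $K\subsetneq SN$ be closed and invariant. In this section \emph{submanifold} means compact, immersed, totally geodesic and of dimension at least two. Let $\Sigma$ be the union of the sets $SM\subset K$, over all submanifolds $M$.

\begin{prop}\label{p:away}
The set $\Sigma$ is a finite union of sets $SM$. Suppose that $X,Y$ follow $K$ and $\cN(X,Y)$ is bounded below by a positive constant. Then, along a subsequence, there are subsets of $X$ and $Y$ that follow $\Sigma$ and for which $\cN$ is still bounded below by a positive constant.
\end{prop}

\subsection{Quoted results}
We use four theorems.

(MS) \emph{Mozes--Shah} \cite{MS}. Every sequence of submanifolds has a subsequence $M_i$ such that $\mu_{M_i}\to\mu_M$ and $SM_i\subset SM$ for some submanifold $M$, possibly $N$ itself.

(Sh) \emph{Shah} \cite[Section 1]{Sh}. Consider an analytic arc in $S\Hn$ whose forward endpoints are not all equal. Under $\phi^t$, as $t\to\infty$, its normalized parameter measure converges in $SN$ to $\mu_M$ for some submanifold $M$. The forward endpoints all lie in the boundary of one lift of $M$.

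(Co) \emph{Cohen} \cite[Theorem 1.4]{Co}. Let $\omega\le0$ be a function on $\R^d$ that vanishes for $|\xi|\le2$ and satisfies
\[ |D^a\omega(\xi)|\le R\langle\xi\rangle^{1-a}\quad(0\le a\le3),\qquad \int_0^\infty\sup_{|\xi|=r}\int_{1/2}^2|\omega(s\xi)|\,ds\,\frac{dr}{1+r^2}\le R. \]
For each $r_1>0$ there is $\psi\in L^2$, supported in $B(0,r_1)$, with $|\hat\psi|\ge1/2$ on $B(0,r_0)$ and $|\hat\psi|\le Ce^{c\omega}$. The constants $r_0,c,C>0$ depend only on $d,R,r_1$.

(JM) \emph{Jaye--Mitkovski} \cite{JM}. Let $\Omega$ be continuous, nondecreasing and convex in $\log r$, with $\Omega(0)=0$ and $\int_1^\infty\Omega(r)r^{-2}dr=\infty$. Let $O\subset\R^d$ contain a ball of radius $r_1$ in each cube of the unit grid. If $\|e^{\Omega(|\xi|)}\hat f\|\le R\|f\|$, then $\|f\|\le C\|1_Of\|$, where $C$ depends only on $d,\Omega,r_1,R$. Equivalently, for every $\eps>0$ and all $f$,
\begin{equation}\label{e:JM}
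\|f\|\le C_\eps\|1_Of\|+\eps\|e^{\Omega(|\xi|)}\hat f\|.
\end{equation}

By (MS), only finitely many of the sets $SM\subset K$ are maximal. This is the first claim of Proposition~\ref{p:away}.

\subsection{Slices of $K$}
For $\zeta\in SN$, the chart $p$ of its geodesic parametrizes the unstable horosphere through $\zeta$ by $\R^d$. For $\cG\subset SN$, let $\cG_\zeta\subset\R^d$ be the set of parameters of points of $\cG$. Changing $\zeta$ within the horosphere moves $\cG_\zeta$ by an isometry, and $K_{\phi^t\zeta}=e^tK_\zeta$.

The unstable foliation is minimal and $K\ne SN$. So there is $r_1>0$ such that every $K_\zeta$ is \emph{porous}: each cube of any side $r$ contains a ball of radius $4r_1r$ disjoint from $K_\zeta$. Define
\[ \beta_k(\zeta)=\sup_{|e|=1}\big|\{r\in[0,3]:\dist(re,K_\zeta)\le k^{-1/3}\}\big|. \]

\begin{lem}\label{l:radial}
For $\zeta\in K\setminus\Sigma$, the sequence $\beta_k(\zeta)$ decreases to $0$.
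\end{lem}
\begin{proof}
Otherwise, by compactness and Fatou's lemma, there is a unit vector $e$ such that $re\in K_\zeta$ for a set of $r\in[0,3]$ of positive measure. Apply (Sh) to this horocycle arc. The limit satisfies $\mu_M(K)>0$, so $SM\subset K$ by ergodicity. The boundary of a lift of $M$ contains an arc of the circle $\R e\cup\{\infty\}$, hence the whole circle. So it contains both endpoints of the geodesic of $\zeta$. Thus $\zeta\in SM\subset\Sigma$, a contradiction.
\end{proof}

The use of multipliers and the iteration over scales in the next proof follow \cite{BD,HS,JM,Co}. The new point is that we allow an exceptional set of frequencies at each scale.

\begin{lem}\label{l:FUP}
Let $\nu$ be an invariant probability measure on $K$, and let $0<\eps<1$. There are $\delta_0>0$ and a compact set $\cG\subset K$ with $\nu(K\setminus(\Sigma\cup\cG))\le\eps$ such that
\[ \|1_{Z(\delta_0)}f\|\le6\sqrt\eps\,\|f\| \]
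whenever $Z\subset\R^d$ is porous, $\zeta\in SN$, and $\supp\hat f\subset\cG_\zeta(1)$.
\end{lem}
\begin{proof}
\emph{Step 1: multipliers at most points.} By Lemma~\ref{l:radial}, the numbers $\bar\beta_k=\int_{K\setminus\Sigma}\beta_k\,d\nu$ decrease to $0$. Choose $k_i$ with $k_{i+1}>2k_i$ and $\bar\beta_{k_i}\le2^{-i}$. Let $v_k=1/k$ on $\bigcup_i[k_i,2k_i]$, and $v_k=0$ elsewhere. Then $\sum v_k=\infty$ and $\sum v_k\bar\beta_k<\infty$. Put
\[ \Omega(r)=\sum_kv_ke^k\log^+(re^{-k}),\qquad w_k=e^{-k}\Omega(e^{k+1})=\sum_{j\le k}v_j(k+1-j)e^{j-k}. \]
Every positive multiple of $\Omega$ satisfies the hypotheses of (JM). Also $w_k\le C/k$, and $\sum w_k\bar\beta_k<\infty$ because $\bar\beta_k$ decreases. Since $K\setminus\Sigma$ is invariant, for large $R$ the set
\[ \cG^0=\Big\{\zeta\in K\setminus\Sigma:\ \sum_kw_k\beta_k(\phi^{-k}\zeta)\le R\Big\} \]
omits at most $\eps^2/2$ of the $\nu$-measure of $K\setminus\Sigma$.

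Let $\zeta\in\cG^0$. For large $k$, take a cutoff $0\le\chi_k\le1$ that equals $1$ on $K_{\phi^{-k}\zeta}(2e^{-k})\cap\{1\le|\xi|\le e\}$. Choose it supported in $K_{\phi^{-k}\zeta}(k^{-1/3})\cap\{1/2\le|\xi|\le3\}$, with $|D^a\chi_k|\le Ck^{a/3}$. The weight
\[ \omega(\xi)=-\sum_kw_ke^k\chi_k(e^{-k}\xi) \]
satisfies the regularity condition in (Co) because $w_k\le C/k$. Its growth integral is at most $C\sum w_k\beta_k(\phi^{-k}\zeta)\le CR$.

Apply (Co) and convolve with a fixed bump function. We obtain $\psi_\zeta$ supported in $B(0,r_1)$ such that $|\hat\psi_\zeta|\ge c$ on $B(0,r_0)$ and
\[ |\hat\psi_\zeta|\le C\langle\xi\rangle^{-d}\ \text{ on }\R^d,\qquad |\hat\psi_\zeta|\le C\langle\xi\rangle^{-d}e^{-c\Omega(|\xi|)}\ \text{ on }K_\zeta(2). \]
All constants are uniform in $\zeta\in\cG^0$.

\emph{Step 2: one scale.} Let $O$ contain a ball of radius $2r_1$ in each unit cube. We claim that for every $\zeta\in SN$ and every $f$ with $\supp\hat f\subset K_\zeta(1)$,
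\begin{equation}\label{e:onescale}
\|1_{\cG^0_\zeta(1)}\hat f\|\le C_\eps\|1_Of\|+\eps\|f\|.
\end{equation}
Let $\eta$ run over a maximal $r_0$-separated subset of $\cG^0_\zeta(1)$. Let $\psi$ be the function of Step 1 attached to a point of $\cG^0_\zeta$ within distance $1$ of $\eta$, and put $f_\eta=\hat\psi(D-\eta)f$. On the concentric balls of radius $r_1$, the function $f_\eta$ depends only on $1_Of$. Applying \eqref{e:JM} to $e^{-i\eta\cdot x}f_\eta$ gives, for any $\eps'>0$,
\[ \|1_{B(\eta,r_0)}\hat f\|\le C\|f_\eta\|\le C_{\eps'}\|\langle D-\eta\rangle^{-d}1_Of\|+\eps'\|\langle D-\eta\rangle^{-d}f\|. \]
Squaring and summing over $\eta$ proves \eqref{e:onescale}.

\emph{Step 3: many scales.} Choose $J$ with $2C_\eps J^{-1/2}\le\eps$, and then a large $\Lambda$. For $1\le j\le J$, choose a ball of radius $4r_1\Lambda^{-j}$ missing $Z$ in each cube of a grid of side $\Lambda^{-j}$. Let $O_j$ and $O_j'$ be the unions of the concentric balls of radii $2r_1\Lambda^{-j}$ and $3r_1\Lambda^{-j}$.

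Let $H_j$ be the convolution of $1-1_{O_j'}$ with a fixed Schwartz probability density, rescaled to have spectrum in $B(0,\Lambda^{j+1}/2)$. Put $\delta_0=r_1\Lambda^{-J}/2$. If $\Lambda$ is large, independently of $Z$, then
\[ 0\le H_j\le1,\qquad H_j\le\tfrac12\ \text{ on }O_j,\qquad H_j\ge2^{-1/J}\ \text{ on }Z(\delta_0). \]

Call $\zeta'\in K$ \emph{$j$-good} if $\phi^{-j\log\Lambda}\zeta'\in\cG^0$. By invariance and Markov's inequality, there is a compact set $\cG$ of the required measure all of whose points are $j$-good for all but $\eps J$ values of $j$.

Let $\|f\|=1$ with $\supp\hat f\subset\cG_\zeta(1)$, and put $f_j=H_{j-1}\cdots H_1f$. Since $\|f_{j+1}\|^2\le\|f_j\|^2-\frac34\|1_{O_j}f_j\|^2$, we have $\sum_j\|1_{O_j}f_j\|^2\le4/3$. Let $\eps_j$ be the norm of the part of $\hat f$ at distance more than $1$ from all $j$-good points. Then $\sum_j\eps_j^2\le\eps J$.

Multiplication by $H_{j-1}\cdots H_1$ is a contraction, and it spreads the spectrum by at most $\Lambda^j-1$. So $\hat f_j$ is supported in $K_\zeta(\Lambda^j)$. Its part at distance more than $\Lambda^j$ from the $j$-good points has norm at most $\eps_j$. Rescaling \eqref{e:onescale} by $\Lambda^j$ gives
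\[ \tfrac12\|1_{Z(\delta_0)}f\|\le\|f_j\|\le C_\eps\|1_{O_j}f_j\|+\eps+\eps_j. \]
The average of the right side over $j$ is at most $2\eps+\sqrt\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{p:away}}
Choose unit vectors $g=g_h$ supported in $Y$ with $\|1_X\cB g\|\ge c$. Take $s$ uniform in $\cI$ and $y$ with density $|g|^2$. Along a subsequence, the law of $\dot\gamma_y(s)$ converges to an invariant probability measure $\nu$ on $K$. Given $\eps$, let $\cG$ and $\delta_0$ be as in Lemma~\ref{l:FUP}. For open neighbourhoods $K'\supset K$ and $\cG'\supset\cG$, put
\[ \Pi(s)=\{x:\dot\gamma_x(s)\in K'\},\qquad G(s)=\{y:\dot\gamma_y(s)\in\cG'\}. \]
We claim that, for small enough neighbourhoods and small $h$,
\begin{equation}\label{e:K2}
\cN(\Pi(T-s),G(s))\le C\eps^{1/8}\qquad(s\in\cI),
\end{equation}
with $C$ independent of $\eps$.

It suffices to prove this eventually along any sequence in which the neighbourhoods shrink and $h\to0$. Put $s'=T-s$ and fix a large $R$. Apply \eqref{e:boxes} with $\alpha=e^{-s'}/R$ and $\beta=e^{-s}/R$, and then Lemma~\ref{l:linear}. Rescale $p$ by $e^{s'}$ and $q$ by $e^s$, so that both balls have radius $O(R)$.

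Pass to a subsequence. The maps $x\mapsto\dot\gamma_x(s')$ and $y\mapsto\dot\gamma_y(s)$ then converge uniformly to parametrizations of two unstable horospheres, composed with similarities. The ratios of these similarities are bounded above and below independently of $R$. So, up to such similarities, the rescaled sets eventually lie in $K_\zeta(C/R)$ and $\cG_{\zeta'}(C/R)$ for some $\zeta,\zeta'$. Porosity is preserved by similarities. For large $R$, Lemma~\ref{l:FUP} therefore bounds each piece by $C\sqrt\eps$. This proves \eqref{e:K2}.

Now fix $\eta>0$ and an open set $\Sigma'\supset\Sigma$. Let $Y''\subset Y$ consist of the points whose rays spend time at least $2\eta T$ outside $\Sigma'$ during $\cI$. Such a ray spends time at least $\eta T$ either in $\cG'$ or in the closed set $SN\setminus(\Sigma'\cup\cG')$. The latter set has $\nu$-measure at most $\eps$. Lemma~\ref{l:scales} handles the first case and Markov's inequality the second, so
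\[ \limsup_{h\to0}\|1_X\cB1_{Y''}g\|\le C\eps^{1/8}/\eta+C\sqrt{\eps/\eta}. \]
The left side does not depend on $\eps$, so it vanishes. Let $\eta\to0$ and shrink $\Sigma'$ slowly with $h$. The sets $Y\setminus Y''$ then follow $\Sigma$, and $\cN(X,Y\setminus Y'')\ge c/2$. Repeat the argument for $X$. \qed

\section{Geodesics with nearly orthogonal normal spaces}\label{s:positive}

\begin{prop}\label{p:positive}
If $M$ is embedded and $2m>n$, then $\sigma(M)>0$.
\end{prop}
\begin{proof}
By Proposition~\ref{p:hyper} we may assume $m\ge3$. Fix a lift $A$ and put $E=A^\perp$. Let $H\cong SO_0(m,1)$ be the subgroup of $SO_0(n,1)$ fixing $E$ pointwise. The group $\Gamma\cap(H\times SO(E))$ consists of the products $g\varrho(g)$, where $g$ runs over a cocompact lattice $\Gamma_0\subset H$ and $\varrho:\Gamma_0\to SO(E)$ is a homomorphism.

Fix a geodesic $\gamma_0\subset A$ whose forward ray equidistributes, with $\xi_\pm$ and $V\supset E$ as in Section~\ref{s:coords}. Let $a_t$ be the translation along $\gamma_0$, and let $\iota\in H$ be a half-turn reversing $\gamma_0$. Let $N_\pm$ be the unipotent groups fixing $\xi_\pm$. Write $N_+=\{n(v):v\in V\}$, so that $a_tn(v)a_{-t}=n(e^tv)$.

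On the open set where $g\xi_+\notin\R\xi_-$, there is a smooth decomposition $g=n_-k(g)a_sn_+$ with $k(g)\in SO(V)$. The geodesic $n_-\gamma_0$ runs from $\partial A$ to $\partial(gA)$, and its pair $(E_-,E_+)$ is isometric to $(E,k(g)E)$.

Consider a product $g=b_0a_{t_1}b_1\cdots a_{t_l}b_l$, where $t_j\ge t/2$ and the $b_j$ lie in a compact subset of that open set. Conjugation by $a_{-t}$ contracts $N_+$. Hence, for fixed $l$ and $t\to\infty$,
\begin{equation}\label{e:chain}
k(g)=k(b_0)\cdots k(b_l)+O(e^{-t/2}).
\end{equation}
Moreover, the geodesic $n_-\gamma_0$ tracks the \emph{legs} $b_0a_{t_1}\cdots b_{j-1}\gamma_0[0,t_j]$, with an error decaying exponentially away from their ends.

\emph{Step 1: connecting two frames.} Put $\delta=e^{-\kappa t}$ with $\kappa>0$ small. Let $q$ range over a bounded subset of $H$ on which the backward rays of $q^{-1}\gamma_0$ equidistribute uniformly. We claim that for large $t$ the lattice $\Gamma_0$ contains an element
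\begin{equation}\label{e:connect}
b\,a_t\,b'\,a_t\,b''q,\qquad b,b',b''=1+O(\delta),
\end{equation}
whose two legs equidistribute, uniformly in $q$.

Take $b$ random, with a smooth bump density on the ball $B_\delta\subset H$. By Lemma~\ref{l:equi}, the leg $b\gamma_0[0,t]$ equidistributes for $b$ outside a bad set of probability $o(1)$. The flow $a_t$ on $\Gamma_0\backslash H$ is exponentially mixing with respect to a fixed Sobolev norm \cite{KlM}. So for small $\kappa$ and every $z\in\Gamma_0\backslash H$, the event $\Gamma_0ba_t\in zB_\delta$ has probability at least $c\operatorname{vol}(B_\delta)$. By Fubini, for $z$ outside a set of measure $o(1)$, this event contains a $b$ that is not bad. The same holds for $\Gamma_0q^{-1}b''^{-1}a_{-t}$. Choosing a common $z$ gives \eqref{e:connect}.

\emph{Step 2: cancelling $\varrho$.} Fix a unit vector $e\in V\cap E^\perp$. By Fubini and almost uniform convergence, there is $q_0\in H$ such that Step 1 applies to $q=n(se)q_0$ for all $s$ in a subset of $[0,1]$ of measure $1/2$. Call the resulting elements $g_s$.

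This subset contains $c\delta^{-1/2}$ points that are $\delta^{1/2}$-separated. By the pigeonhole principle, two of them, $s_1>s_2$, satisfy $\varrho(g_{s_1}g_{s_2}^{-1})=1+O(\delta^c)$. Let $g_e\in\Gamma$ be the element above $g_{s_1}g_{s_2}^{-1}$, and put $t'=t+\log(s_1-s_2)\in[t/2,t]$. Using $a_{-t}\iota=\iota a_t$, we obtain
\[ g_e\iota=b_0a_tb_1a_{t'}b_2a_{t'}b_3a_tb_4. \]
Here $b_2=n(e)\iota+O(\delta^c)$, and the other $b_j$ are $1+O(\delta^c)$. All four legs equidistribute, because $\mu_M$ is invariant under reversal.

The rotation $k(n(e)\iota)$ agrees with $\iota|_V$ on $(\iota e)^\perp$, and $\det\iota|_V=-1$. So it is $\iota|_V$ followed by the reflection in $e^\perp$. As $e$ turns in a two-plane, which is possible since $m\ge3$, this element runs over a coset $\mathsf K$ of a circle of plane rotations.

\emph{Step 3: choosing the total rotation.} The set $\mathsf S$ of values $k(\iota u)$, for $u\in\Gamma\cap SO_0(n,1)$, is dense in $SO(V)$. Indeed, given $k\in SO(V)$, mixing of the frame flow provides $u$ with $\iota u=bka_sb'$, where $b,b'$ are near $1$ and $s$ is large. Now use \eqref{e:chain}.

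The generators of plane rotations span $\mathfrak{so}(V)$. So for suitable $k_j\in\mathsf S$, the set $\mathsf Kk_1\cdots\mathsf Kk_J$ has nonempty interior. Its left translates by $\mathsf S$ cover $SO(V)$. Since $2\dim E\le\dim V$, some rotation $k_*$ satisfies $k_*E\perp E$. Hence there are $u_j$ and $e_j$, independent of $t$, with
\[ k(\iota u_0)\,k(n(e_1)\iota)\,k(\iota u_1)\cdots k(n(e_J)\iota)\,k(\iota u_J)=k_*. \]

Put $u=u_0g_{e_1}u_1\cdots g_{e_J}u_J\in\Gamma$. By \eqref{e:chain}, $k(\iota u)=k_*+O(e^{-ct})$. So the geodesic $\gamma$ from $[\xi_+]\in\partial A$ to $[u\xi_+]\in\partial(uA)$ has $\vartheta(\gamma)=O(e^{-ct})$. It tracks $4J$ equidistributing legs, of total length at most $4Jt$. Both of its ends are asymptotic in $N$ to the forward ray of $\gamma_0$. Put the time origin in the middle of the legs and take $T=8Jt$. Then all conditions of Definition~\ref{d:sigma} hold for small $\sigma>0$.
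\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:support}}\label{s:proofs}

On a hyperbolic manifold $\lambda(\mu)=1$ for every invariant $\mu$. So Theorem~\ref{t:general} gives $\cC(\mu)\le2\pi$ in all cases.

\begin{proof}[Proof of Theorem \ref{t:main}]
Together with Proposition~\ref{p:upper}, this gives $\cC(\mu_M)\le2\pi/(1+\sigma(M))$. For the converse, suppose that $\cC(\mu_M)<\pi/\rho$ with $1/2<\rho<1$.

Let $b_1\ge0$ be smooth and vanish exactly on $SM$. Apply Proposition~\ref{p:reduce} with $b=kb_1$, and let $k\to\infty$ with $h=h_k\to0$. The resulting sets follow $SM$, so $2m>n$ by Proposition~\ref{p:near}(2). Thus $\cC(\mu_M)=2\pi$ when $2m\le n$. In that case $\sigma(M)=0$, because $E_+$ and $E_-$ always intersect.

Let $2m>n$, so that $\mu_M$ is ergodic. Choose smooth real functions $a_j$ dense in $C(SN;\R)$, and use instead
\[ b=k\sum_{j\le k}\big(a_j^L-\mu_M(a_j)\big)^2. \]
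For $L=L_k$ large we have $\|b\|_{L^2(\mu_M)}<c_1$. If $h_k\to0$ fast enough, the rays to points of $X$ and $Y$ equidistribute uniformly. By Proposition~\ref{p:near}(3), $2\rho\le1+\sigma(M)$. This proves the formula. Parts (2) and (3) follow from Propositions~\ref{p:positive} and~\ref{p:hyper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:support}]
Let $K$ be the union of $\supp\mu$ and its image under reversal. Proper closed invariant sets have Liouville measure zero, so $K\ne SN$. Define $\Sigma$ as in Section~\ref{s:away}, and let $b_1\ge0$ be smooth and vanish exactly on $K$.

Suppose that $\cC(\mu)<\pi/\rho$ with $1/2<\rho<1$. Proposition~\ref{p:reduce}, with $b=kb_1$ and $k\to\infty$, gives sets that follow $K$ and have $\cN$ bounded below. By Proposition~\ref{p:away} we may assume that they follow $\Sigma$. Proposition~\ref{p:near}(1) then gives $\rho\le3/4$. Hence $\cC(\mu)\ge4\pi/3$, which proves (1). Together with Proposition~\ref{p:upper}, it also proves (3).

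Under the hypothesis of (2) we have $\mu(\Sigma)=0$. So there is a smooth $b_0\ge0$ with $\|b_0\|_{L^2(\mu)}<c_1$ that equals $2/((2\rho-1)c_1)$ near $\Sigma$. Repeat the argument with $b=b_0+kb_1$. By the definition of $X$, each of its rays now spends at most half of $\cI$ in a fixed neighbourhood of $\Sigma$. So no nonempty subsets of $X$ follow $\Sigma$, contradicting Proposition~\ref{p:away}. Thus $\cC(\mu)\ge\pi/\rho$ for every $\rho\in(1/2,1)$, and $\cC(\mu)=2\pi$.
\end{proof}

\begin{thebibliography}{ADM}
\bibitem[An]{An} N. Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008).
\bibitem[AN]{AN} N. Anantharaman and S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).
\bibitem[ADM]{ADM} J. Athreya, S. Dyatlov and N. Miller, \emph{Semiclassical measures for complex hyperbolic quotients}, arXiv:2402.06477.
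\bibitem[BRV]{BRV} J. A. Barcel\'o, A. Ruiz and L. Vega, \emph{Weighted estimates for the Helmholtz equation and some applications}, J. Funct. Anal. 150 (1997).
\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).
\bibitem[Br]{Br} S. Brooks, \emph{Logarithmic-scale quasimodes that do not equidistribute}, arXiv:1303.2484.
\bibitem[CS]{CS} A. Carbery and F. Soria, \emph{Pointwise Fourier inversion and localisation in $\R^n$}, J. Fourier Anal. Appl. 3 (1997).
\bibitem[Co]{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025).
\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018).
\bibitem[DZ]{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
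\bibitem[Es]{Es} S. Eswarathasan, \emph{Entropy of logarithmic modes}, arXiv:2102.13528.
\bibitem[EN]{EN} S. Eswarathasan and S. Nonnenmacher, \emph{Strong scarring of logarithmic quasimodes}, arXiv:1507.08371.
\bibitem[ES]{ES} S. Eswarathasan and L. Silberman, \emph{Scarring of quasimodes on hyperbolic manifolds}, arXiv:1609.04912.
\bibitem[HH]{HH} U. Haagerup and P. de la Harpe, \emph{The numerical radius of a nilpotent operator on a Hilbert space}, Proc. Amer. Math. Soc. 115 (1992).
\bibitem[HS]{HS} R. Han and W. Schlag, \emph{A higher-dimensional Bourgain--Dyatlov fractal uncertainty principle}, Anal. PDE 13 (2020).
\bibitem[JM]{JM} B. Jaye and M. Mitkovski, \emph{Quantitative uniqueness properties for $L^2$ functions with fast decaying, or sparsely supported, Fourier transform}, Int. Math. Res. Not. (2022).
\bibitem[Ki]{Ki} E. Kim, \emph{Characterizing the support of semiclassical measures for higher-dimensional cat maps}, with an appendix by T. C. Anderson and R. J. Lemke Oliver, preprint, 2024.
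\bibitem[KM]{KM} E. Kim and N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.
\bibitem[KlM]{KlM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. 171 (1996).
\bibitem[MS]{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).
\bibitem[Sh]{Sh} N. Shah, \emph{Limiting distributions of curves under geodesic flow on hyperbolic manifolds}, Duke Math. J. 148 (2009).
\bibitem[Si]{Si} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).
\bibitem[VS]{VS} E. Vergini and D. Schneider, \emph{Asymptotic behaviour of matrix elements between scar functions}, J. Phys. A 38 (2005).
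\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
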